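\documentclass[leqno,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{facts}[theorem]{\indent\sc Facts}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}
\newtheorem{notation}[theorem]{\indent\sc Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Li}{{\rm Li}}
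\newcommand{\ev}{{\rm Eval}}
\newcommand{\eps}{\varepsilon}

\title{Where can polylogarithms at algebraic points be dependent?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_1,\ldots,f_n$ form a system of $G$-functions in $m$ variables, and let $\eps>0$.
Consider the algebraic points $\xi$, of any degree and any height, at which the values $f_i(\xi)$ satisfy a linear relation with algebraic coefficients, at places where the total proximity of $\xi$ to the origin is at least $\eps(1+h(\xi))$.
We prove a theorem of Mordell--Lang type: all but finitely many of these points lie on finitely many subvarieties, along each of which the functions themselves satisfy a relation.
This applies to the Lerch functions at $m$ distinct points.
In the $p$-adic case the metric condition disappears along cyclotomic towers, and we obtain a theorem of Manin--Mumford type for Coleman's polylogarithms.
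If the numbers $\Li_s(\zeta_i)$, $1\le s\le r$, $1\le i\le m$, at roots of unity of such a tower satisfy a polynomial relation of bounded degree over the tower, then one or two of the $\zeta_i$ satisfy a multiplicative relation with bounded exponents.
\end{abstract}

\noindent\textit{Key words}: Lerch function, $p$-adic polylogarithms, $G$-functions, linear independence, graded Pad\'e approximation.

\section{Introduction}

For a rational number $0\le x<1$ and an integer $s\ge0$, the Lerch function
$$
\Phi_s(x,z)=\sum_{k=1}^{\infty}\frac{z^k}{(k+x)^s}
$$
converges in the open unit disc of $\C$ and of every $\C_p$. The polylogarithm is $\Li_s(z)=\Phi_s(0,z)$. We have
\begin{equation}\label{ode}
\Bigl(z\frac{d}{dz}+x\Bigr)\Phi_s(x,z)=\Phi_{s-1}(x,z)\quad(s\ge1),\qquad \Phi_0(x,z)=\frac{z}{1-z}\,.
\end{equation}
Fix positive integers $r,m$. By (\ref{ode}), the constant $1$ and the $rm$ functions $\Phi_s(x,z_i)$, $1\le s\le r$, $1\le i\le m$, solve a linear differential system in $z_1,\ldots,z_m$. We ask at which points of $\Qb^m$ their values satisfy a linear or polynomial relation with algebraic coefficients. Such points exist, because of identities like
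$$
b\,\Li_1(1-u^a)=a\,\Li_1(1-u^b),\qquad 2\,\Li_2(z)+2\,\Li_2(-z)=\Li_2(z^2),
$$
which hold along subvarieties. The problem is to show that there are few others.

At one rational point close to the origin, the linear independence of $1,\Li_1,\ldots,\Li_r$ is due to E.~M.~Niki\v{s}in \cite{Ni}, and M.~Hata \cite{Ha} sharpened it. G.~Rhin and P.~Toffin \cite{RT} dealt with logarithms at several points. S.~David, N.~Hirata-Kohno and M.~Kawashima \cite{DHK1}, \cite{DHK2} obtained a criterion for all $r$ and $m$, over any number field and at any place, and Kawashima \cite{Ka} has extended it to multiple polylogarithms and to products. These works rest on explicit Pad\'e approximants. General $G$-functions of one variable were treated through Siegel's lemma by A.~I.~Galochkin \cite{Ga}, E.~Bombieri \cite{Bo2}, D.~V. and G.~V.~Chudnovsky \cite{CC} and Y.~Andr\'e \cite{An1}.

To compare such results, suppose that a relation over a number field $E$ holds at $\xi\in E^m$ in a completion $E_w$, and put
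$$
\eta=\frac{[E_w:\Q_w]}{[E:\Q]}\,\log\frac1{\max_i|\xi_i|_w}\,.
$$
This number never exceeds the logarithmic height $h(\xi)$. Our main result, Theorem~\ref{main}, describes the points with $\eta\ge\eps(1+h(\xi))$, for \emph{every} $\eps>0$ and with \emph{no restriction on the degree or the height}. Their Zariski closure consists of finitely many points and of finitely many subvarieties carrying a functional relation. The theorem holds for general systems of $G$-functions, and the contributions of several places may be added.

\begin{remark}
The criterion of \cite[Theorem 1]{DHK2} excludes linear relations when
$\eta>\frac{rm}{rm+1}h(\xi)+C$, with an explicit constant $C=C(r,m,x)>0$. It allows no exception. We replace both constants by $\eps$, at the price of an exceptional set. The identities above show that some exceptional set is then unavoidable (Example~\ref{exneed}).
\end{remark}

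\begin{remark}
In one variable, Bombieri's principle of global relations \cite{Bo2}, \cite[Chapter VII]{An1} bounds the height of the points where a non-trivial relation of given degree holds at all relevant places. Finiteness follows only once the degree of the point is bounded. See \cite{An2} for a survey, \cite{Or} for explicit constants and \cite{BBU} for a recent application. To our knowledge these results give no information on points of small height and growing degree. That range contains the roots of unity, where Coleman's $p$-adic polylogarithms compute the values of $p$-adic Dirichlet $L$-functions \cite{Co}. Theorem~\ref{roots} treats these points.
\end{remark}

\begin{remark}
We do not prove the transcendence of any value, nor do we decide whether a given point is exceptional. The exceptional set depends on $\eps$. It has to do so for general $G$-functions, since some transcendental hypergeometric functions take algebraic values at infinitely many algebraic points \cite{Wo}.
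\end{remark}

The proof has three steps. First, we regard the coefficient vector of a relation as the initial value of a solution of the adjoint system, and we construct an auxiliary polynomial of large degree in this vector. This idea comes from the graded Pad\'e approximations of G.~V.~Chudnovsky \cite{Ch}, developed by W.~Zudilin \cite{Zu} and by S.~Fischler and T.~Rivoal \cite{FR}. We work modulo the ideal of a finite family of such solutions, and along a subvariety which need not contain the origin. Second, the product formula shows that the polynomial vanishes to high order at all points of the family at once. Third, a Wronskian in the manner of Shidlovsky and of Bertrand--Beukers \cite{BB} gives a hypersurface with high multiplicity at some of these points, and an induction exhausts the family. The passage to a hypersurface of bounded degree follows the approach of M.~Waldschmidt \cite{Wa} to Bombieri's theorem on algebraic values of meromorphic maps \cite{Bo1}.

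\section{Notation and main results}

Let $E$ be a number field. For a place $w$ of $E$, the absolute value $|\cdot|_w$ extends a standard one of $\Q$, and $n_w=[E_w:\Q_w]/[E:\Q]$. For $\xi\in E^m$ we put $|\xi|_w=\max_i|\xi_i|_w$ and $h(\xi)=\sum_wn_w\log^+|\xi|_w$. We write $z=(z_1,\ldots,z_m)$ and $\partial_i=\partial/\partial z_i$. The letter $\kappa$ denotes a multi-index, of length $|\kappa|$. Let $K$ be a number field, with ring of integers $\OK$.

Let $0\ne Q\in\OK[z]$, and let $A_1,\ldots,A_m\in Q^{-1}{\rm M}_n(K[z])$ be such that the system $\partial_iy=A_iy$ $(1\le i\le m)$ is integrable. Define matrices $\Gamma_\kappa$ by
\begin{equation}\label{gamma}
\Gamma_0=1,\qquad(\kappa_i+1)\Gamma_{\kappa+\mathbf e_i}=\partial_i\Gamma_\kappa-A_i\Gamma_\kappa ,
\end{equation}
where $\mathbf e_i$ is the $i$-th unit vector. If $Q(\xi)\neq0$, then $\sum_\kappa\Gamma_\kappa(\xi)(z-\xi)^\kappa$ is the inverse of the fundamental matrix normalized at $\xi$.

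\begin{definition}\label{Gsys}
A solution $f={}^t(f_1,\ldots,f_n)\in K[[z]]^n$ is a \emph{$G$-system} if there are $C>1$ and positive integers $d_k\le C^{k+1}$ such that the following holds for $|\kappa|\le k$.
\begin{itemize}
\item[(i)] The coefficients of $z^\kappa$ in $f$ lie in $d_k^{-1}\OK$, and their conjugates have modulus at most $C^{k+1}$.
\item[(ii)] The matrix $d_kQ^{|\kappa|}\Gamma_\kappa$ has entries in $\OK[z]$.
\end{itemize}
\end{definition}

\begin{facts}\label{facts}
(i) Let $m=1$. Then (ii) is Galochkin's condition for the adjoint system. It follows from (i) when $f_1,\ldots,f_n$ are linearly independent over $K(z)$. Indeed the system itself satisfies Galochkin's condition by Chudnovsky's theorem, and the condition is preserved by duality (\cite{CC}, \cite[Chapters IV and VI]{An1}, \cite[Chapters VII and VIII]{DGS}).

(ii) Let $1,g_1,\ldots,g_l$ be a linearly independent $G$-system in one variable. The monomials of degree at most $D$ in the $lm$ functions $g_a(z_i)$ form a $G$-system in $m$ variables. Indeed the entries of its inverse fundamental matrix are polynomials over $\Z$, of degree at most $D$, in the entries of the $m$ inverse fundamental matrices in one variable.
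\end{facts}

We fix a $G$-system, and for each place $v$ of $K$ a real number $R_v>0$ such that $f$ converges on the polydisc $|z|_v<R_v$. We require $R_v\le1$ for almost all $v$, and we put $R_w=R_v$ for $w\mid v$.

\begin{definition}
Let $E\supset K$ be a number field, let $\xi\in E^m\setminus\{0\}$ satisfy $Q(\xi)\ne0$, and let $c\in E^n\setminus\{0\}$ be a row vector. Let $\W(\xi,c)$ be the finite set of places $w$ of $E$ such that $|\xi|_w<R_w$ and $c\,f(\xi)=0$ in $E_w$. The \emph{proximity} of the relation is
$$
\eta(\xi,c)=\sum_{w\in\W(\xi,c)}n_w\log\frac{R_w}{|\xi|_w}\,.
$$
It does not depend on $E$. For $\eps>0$, let $\Xi_\eps$ be the set of $\xi\in\Qb^m\setminus\{0\}$ with $Q(\xi)\ne0$ such that
\begin{equation}\label{cond}
\eta(\xi,c)\ge\eps\,(1+h(\xi))
\end{equation}
for some $c\in\Qb^n\setminus\{0\}$.
\end{definition}

No condition is imposed on the height of $c$. The set $\Xi_\eps$ is stable under ${\rm Gal}(\Qb/K)$.

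\begin{definition}
Let $V\subset\A^m$ be an irreducible subvariety over $\Qb$ of positive dimension. Let $E\supset K$ be a number field over which $V$ is defined, let $\xi\in V(E)$ be a smooth point with $Q(\xi)\ne0$, and let $w$ be a place of $E$ with $|\xi|_w<R_w$. The $f_i$ then define $w$-adic analytic germs on $V$ at $\xi$. We call $V$ \emph{special} if, for some such $E,\xi,w$, these germs are linearly dependent over the algebraic closure of the function field $E(V)$.
\end{definition}

Thus along a special subvariety the $f_i$ satisfy a linear relation whose coefficients are algebraic functions defined over $\Qb$.

\begin{theorem}\label{main}
For every $\eps>0$, the Zariski closure of $\Xi_\eps$ is the union of a finite set and of finitely many special subvarieties.
\end{theorem}

This follows by applying the next statement to the irreducible components of the closure.

\begin{theorem}\label{quant}
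Let $V$ be irreducible, of dimension $e\ge1$, and not special. There is a constant $C$ such that, for every $0<\eps\le1$, the set $\Xi_\eps\cap V$ lies in a hypersurface which does not contain $V$ and has degree at most
$$
C\,\eps^{-(e+1)(n-1)}\bigl(\log(2/\eps)\bigr)^n .
$$
\end{theorem}

We now state the consequences for the Lerch functions. Fix $x\in\Q\cap[0,1)$ and positive integers $r,m,D$. We say that numbers are \emph{$D$-independent} over a field if they satisfy no non-zero polynomial of degree at most $D$ over it. For $D=1$ this is linear independence together with $1$.

\begin{theorem}\label{lerch}
Let $\eps>0$. There is a non-zero $H\in\Z[z_1,\ldots,z_m]$ with the following property. Let $E$ be any number field, $w$ any place of $E$, and $\xi\in(E^\times)^m$ a point with
\begin{equation}\label{metric}
n_w\log(1/|\xi|_w)\ge\eps\,(1+h(\xi)).
\end{equation}
If $H(\xi)\ne0$, the $rm$ numbers $\Phi_s(x,\xi_i)\in E_w$ $(1\le s\le r,\ 1\le i\le m)$ are $D$-independent over $E$.

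For fixed pairwise distinct $\alpha_1,\ldots,\alpha_m\in\Qb^\times$ and $\xi=(\alpha_1/\beta,\ldots,\alpha_m/\beta)$, condition $(\ref{metric})$ implies the same conclusion for all but finitely many $\beta\in\Qb^\times$.
\end{theorem}

Let $S$ be a finite set of primes, and let $\mu_S$ be the group of roots of unity whose order has all its prime factors in $S$. We say that $(\zeta_1,\ldots,\zeta_m)$ is \emph{$B$-free} if every $\zeta_i$ has order greater than $B$, and $\zeta_i^a\ne\zeta_j^b$ whenever $i\ne j$ and $0<|a|,|b|\le B$.

\begin{theorem}\label{roots}
Let $p\notin S$ be a prime and $K\subset\C_p$ a number field. Let $\alpha_1,\ldots,\alpha_m\in K$ satisfy $0<|\alpha_i|_p<1$. There is $B$ such that, for every $B$-free $(\zeta_1,\ldots,\zeta_m)\in\mu_S^m$, each of the following families of $rm$ numbers is $D$-independent over $K(\mu_S)$:
\begin{itemize}
\item[\rm(i)] the values $\Phi_s(x,\alpha_i\zeta_i)$, for $1\le s\le r$ and $1\le i\le m$;
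\item[\rm(ii)] the values $\Li_s(\zeta_i)$ of Coleman's $p$-adic polylogarithms, for $1\le s\le r$ and $1\le i\le m$.
\end{itemize}
\end{theorem}

In (i) nothing is required of the $\alpha_i$ beyond convergence. In (ii) a freeness condition is necessary, in view of the inversion and distribution relations. Multiplicative relations among three or more of the $\zeta_i$ are allowed.

\section{Construction of Pad\'e approximants along a subvariety}

Sections 3 to 5 prove Theorem~\ref{quant}. We fix $V$ and $\eps$. After enlarging $K$, we assume that $V$ is defined over $K$, and we put $\kk=K(V)$. We may assume that $Q$ does not vanish identically on $V$, since otherwise $\Xi_\eps\cap V$ is empty.

The constants $C,C_0,C_1,\ldots\ge1$ depend only on the $G$-system, the radii and $V$; the value of $C$ may change from line to line. The constants implied by $O(\cdot)$ may depend on everything except the parameter $N$, which will tend to infinity.

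\begin{notation}\label{coord}
(i) Number the coordinates so that $u=(z_1,\ldots,z_e)$ is a transcendence basis of $\kk$. For $i>e$, choose $0\ne F_i\in\OK[u,Z]$ of least degree in $Z$ with $F_i(u,z_i)=0$ on $V$, and put $\Delta_i=(\partial F_i/\partial Z)(u,z_i)$. The polynomial $b=Q\prod_{i>e}\Delta_i$ is not identically zero on $V$. Put $V^\circ=V\setminus\{b=0\}$. At $\xi\in V^\circ(E)$ the variety $V$ is smooth, with local parameters $t=u-u(\xi)$. The expansion $z(t)\in E[[t]]^m$ of the coordinates embeds $\kk$ into the fraction field of $E[[t]]$.

(ii) Choose a generator $\vartheta$ of $\kk$ over $K(u)$ whose minimal polynomial has coefficients in $\OK[u]$, and $0\ne b_1\in\OK[u]$ with $b_1z_i\in\OK[u,\vartheta]$ for all $i$. On the free $\OK[u]$-module $\OK[u,\vartheta]$, multiplication by $b_1$ or by $b_1z_i$ is given by a fixed matrix of polynomials. Hence, for $M\ge1$ and $|\kappa|\le M$, the matrix of $b_1^Mz^\kappa$ has entries of degree at most $CM$, whose coefficients have all their conjugates bounded by $C^M$.

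(iii) Put $\dd(T,L)=d_T\,d_{\lfloor T/2\rfloor}\cdots d_{\lfloor T/L\rfloor}$, so that
\begin{equation}\label{den}
\log\dd(T,L)\le C\bigl(T(1+\log L)+L\bigr).
\end{equation}
If $L$ non-negative integers have sum at most $T$, the $i$-th largest is at most $T/i$. Consider then power series whose coefficients of degree at most $k$ are made integral by $d_k$, for every $k$. In a product of at most $L$ of them, the coefficients of degree at most $T$ are made integral by $\dd(T,L)$. The same holds locally at each finite place.
\end{notation}

A \emph{leaf} is a pair $j=(\xi,c)$ satisfying (\ref{cond}), with $\xi\in V^\circ$. We attach to it the row vector
\begin{equation}\label{leaf}
c(t)=c\sum_\kappa\Gamma_\kappa(\xi)\,(z(t)-\xi)^\kappa\in E[[t]]^n .
\end{equation}
Put $\tilde A_i=\sum_l(\partial z_l/\partial u_i)A_l$ for $1\le i\le e$. Then $\partial c(t)/\partial t_i=-c(t)\tilde A_i$. For $w\in\W(\xi,c)$, the germ $\varphi(t)=f(z(t))\in E_w[[t]]^n$ satisfies $\partial\varphi/\partial t_i=\tilde A_i\varphi$. So the product of the two is constant, and
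\begin{equation}\label{orth}
c(t)\,\varphi(t)=c\,f(\xi)=0 .
\end{equation}

Let $X=(X_1,\ldots,X_n)$ be a row of variables, and let $\ev_j$ be the homomorphism on $\kk[X]$ given by $z\mapsto z(t)$, $X\mapsto c(t)$. For a finite set $J$ of leaves and $L\ge0$, let $I_L(J)$ be the space of forms of degree $L$ in $\kk[X]$ killed by $\ev_j$ for all $j\in J$. Put
$$
\mathcal R_L=\kk[X]_L/I_L(J),\qquad\rho_L(J)=\dim_\kk\mathcal R_L\le(L+1)^{n-1}.
$$
We now fix a non-empty $J$ and an integer $L\ge8$. Write $\rho=\rho_L(J)$ and $\delta=\rho-\rho_{L-1}(J)$, and choose monomials $\mu_1,\ldots,\mu_\rho$ in $X$ forming a basis of $\mathcal R_L$. The next lemma is the only place where we use that $V$ is not special.

\begin{lemma}\label{elim}
We have $0\le\delta\le n\rho/L$. There are forms $\psi_1,\ldots,\psi_\delta\in\Z[X]_L$ and polynomials $g,g_{i,a}\in\OK[z,Y_1,\ldots,Y_n]$, of degree at most $\rho$ in $Y$, with the following property. For every $(\xi,c)\in J$ and $w\in\W(\xi,c)$, the series $g(z(t),\varphi(t))$ is non-zero, and
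$$
g(z(t),\varphi(t))\,\mu_i(c(t))=\sum_{a=1}^{\delta}g_{i,a}(z(t),\varphi(t))\,\psi_a(c(t))\qquad(1\le i\le\rho).
$$
\end{lemma}

\begin{proof}
The forms killed by one map $\ev_j$ generate a homogeneous prime ideal, which does not contain all the $X_i$. The ideal $I=\bigoplus_lI_l(J)$ is a finite intersection of such primes. Hence $\mathcal R=\kk[X]/I$ is reduced, and every geometric component of the cone defined by $I$ has positive dimension.

Fix a leaf in $J$ and one of its places $w$. Let $\Omega$ be an algebraic closure of the fraction field of $E_w[[t]]$, and let $\overline\kk$ be the algebraic closure of $\kk$ in $\Omega$. The ring $\mathcal R\otimes_\kk\Omega$ is reduced, as the characteristic is zero. Each component of the cone over $\Omega$ is defined over $\overline\kk$, so it contains a non-zero point of $\overline\kk^{\,n}$. The linear form $X\varphi$ does not vanish at this point, because $V$ is not special. So $X\varphi$ lies in no minimal prime of $\mathcal R\otimes\Omega$, and it is not a zero divisor.

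Let $\Lambda(Y)$ be the matrix of multiplication by $\sum X_iY_i$ from $\mathcal R_{L-1}$ to $\mathcal R_L$, using the basis $(\mu_i)$ of the target. Its entries are linear forms in $Y$ over $\kk$. We have just shown that the columns of $\Lambda(\varphi)$ are independent. In particular $\delta\ge0$. Since there are finitely many leaves and places, we can choose one integer matrix $\Lambda_0$ of size $\rho\times\delta$ such that $g(Y)=\det(\Lambda(Y)\mid\Lambda_0)$ is non-zero at every $Y=\varphi$. Let $\psi_a$ be the combination of the $\mu_i$ given by the $a$-th column of $\Lambda_0$. By Cramer's rule there are $g_{i,a}\in\kk[Y]$, of degree at most $\rho$, with
$$
g\mu_i-\sum_ag_{i,a}\psi_a\in\Bigl(\sum_lX_lY_l\Bigr)\,\mathcal R_{L-1}[Y].
$$
Substitute $X=c(t)$ and $Y=\varphi(t)$, and use (\ref{orth}). Multiplying $g$ and the $g_{i,a}$ by an element of $\OK[z]$ which is non-zero on $V$, we get the stated identities.

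It remains to bound $\delta$. The monomials outside the initial ideal of $I$, for some monomial order, form a basis of $\mathcal R$ which is closed under taking divisors. The sum of all exponents of its members of degree $L$ is $L\rho$. Every non-zero term of this sum is the exponent of $X_i$ in $X_i\mu$, for a pair $(i,\mu)$ with $\mu$ a member of degree $L-1$. For given $\mu$ these exponents add up to $L-1+n$. Hence $L\rho\le(L+n-1)(\rho-\delta)$, which gives $\delta\le n\rho/L$.
\end{proof}

The $\rho$ monomials are thus controlled by only $\delta$ forms, and $\delta/\rho$ is small for large $L$. This allows a high order of approximation with small coefficients.

\begin{proposition}\label{pade}
There is $C_0$ with the following property. Let $\gamma\ge1$ be an integer with $C_0\gamma^e\le L$. Let $N\ge2$ and $M=\gamma N$. There are $P_1,\ldots,P_\rho\in\Z[u]$, not all zero and of degree less than $N$ in each variable, such that:
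\begin{itemize}
\item[\rm(i)] for $1\le a\le\delta$, the sum of the terms of total degree less than $M$ of the series
$$
\mathcal S_a(z)=\sum_{i=1}^\rho P_i(u)\,g_{i,a}(z,f(z))\in K[[z]]
$$
vanishes identically on $V$;
\item[\rm(ii)] the largest modulus $|P|$ of a coefficient of the $P_i$ satisfies
$$
\log|P|\le C\,\frac{\gamma^e\log L}{L}\,M+O(\log N).
$$
\end{itemize}
\end{proposition}

\begin{proof}
By Notation~\ref{coord}\,(ii), a polynomial of degree less than $M$ vanishes on $V$ if and only if its coefficients satisfy a certain system of at most $CM^e$ linear equations over $\OK$. The conjugates of the coefficients of this system are bounded by $C^M$.

The coefficients of degree less than $M$ of $g_{i,a}(z,f(z))$ are made integral by $\dd(M,\rho)$. By (\ref{den}) and $\rho\le(L+1)^{n-1}$, we have $\log\dd(M,\rho)\le CM\log L+O(1)$. The conjugates of these coefficients are $O(C^M)$, since all conjugates of $f$ converge on a fixed polydisc.

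Writing everything in a $\Z$-basis of $\OK$, we turn (i) into at most $C\delta M^e$ linear equations in $\rho N^e$ unknowns. Their coefficients are rational integers bounded by $\exp(CM\log L+O(1))$. By Lemma~\ref{elim}, the ratio of the number of equations to the number of unknowns is at most $Cn\gamma^e/L$. This is at most $1/2$ if $C_0$ is large. Siegel's lemma gives (ii).
\end{proof}

We put
$$
P=\sum_{i=1}^\rho P_i(u)\,\mu_i(X).
$$
Since the $u_i$ are algebraically independent on $V$, we have $P\notin I_L(J)$.

\section{Metric estimates and vanishing along the leaves}

For a power series $F=\sum F_\kappa t^\kappa$ over $E_w$, a radius $t_w>0$ and $0\le T\le\infty$, put
$$
\|F\|_{T}=\max_{|\kappa|\le T}|F_\kappa|_w\,t_w^{|\kappa|}\quad(w\text{ finite}),\qquad
\|F\|_{T}=\sum_{|\kappa|\le T}|F_\kappa|_w\,t_w^{|\kappa|}\quad(w\text{ infinite}),
$$
the maximum being a supremum if $T=\infty$. These seminorms are submultiplicative.

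\begin{lemma}\label{radii}
Let $(\xi,c)$ be a leaf defined over $E$. There are radii $0<t_w\le1$, equal to $1$ for almost all $w$, such that
\begin{equation}\label{sumradii}
\sum_wn_w\log(1/t_w)\le C(1+h(\xi))+\log(8/\eps),
\end{equation}
and such that, for all $i$, all integers $T\ge0$ and all monomials $\mu$ of degree $L$,
\begin{align*}
\|z_i(t)-\xi_i\|_\infty&\le\min(1,|\xi|_w),&\|\mu(c(t))\|_T&\le|c|_w^L\,|\dd(T,L)|_w^{-1}&&(w\text{ finite}),\\
\|z_i(t)-\xi_i\|_\infty&\le\tfrac{\eps}{8}\min(1,|\xi|_w),&\|\mu(c(t))\|_T&\le(2n|c|_w)^L&&(w\text{ infinite}).
\end{align*}
\end{lemma}

\begin{proof}
Put $H_w=\max(1,|\xi|_w)^C$ for finite $w$, and $H_w=C\max(1,|\xi|_w)^C$ for infinite $w$, with $C$ sufficiently large.

We begin with Eisenstein's argument. Let $i>e$ and $\Delta=\Delta_i(\xi)$. Substitute $u=u(\xi)+\Delta^2t'$ and $z_i=\xi_i+\Delta y$ in the equation $F_i=0$, and divide by $\Delta^2$. We obtain $y=\Psi(t',y)$, where each monomial of $\Psi$ is divisible by $y^2$ or by some $t'_l$. The coefficients of $\Psi$ are the values at $\xi$ of fixed polynomials over $\OK$. So the maximum of their absolute values (their sum, if $w$ is infinite) is at most $H_w$, and $|\Delta|_w\le H_w$. For the radius $H_w^{-2}$ in $t'$, the map $y\mapsto\Psi(t',y)$ therefore preserves the ball $\|y\|_\infty\le H_w^{-1}$. Its iterates starting from $0$ converge formally to the solution. Consequently all $z_i(t)-\xi_i$ have norm at most $1$ for the radius
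$$
t'_w=H_w^{-2}\prod_{i>e}\min(1,|\Delta_i(\xi)|_w)^2
$$
in $t$. Put $\theta_w=\min(1,|\xi|_w)\min(1,|Q(\xi)|_w)H_w^{-1}$, multiplied by $\eps/8$ if $w$ is infinite, and take $t_w=\theta_wt'_w$. As $z_i(t)-\xi_i$ has no constant term, we get $\|z_i(t)-\xi_i\|_\infty\le\theta_w$. Inequality (\ref{sumradii}) follows from the product formula, applied to $Q(\xi)$, to the $\Delta_i(\xi)$ and to a non-zero coordinate of $\xi$.

By (\ref{gamma}), the entries of $Q^{|\kappa|}\Gamma_\kappa$ are polynomials of degree at most $C|\kappa|$. At each infinite place, the sum of the moduli of their coefficients is at most $C^{|\kappa|}|\kappa|!/\kappa!\le(mC)^{|\kappa|}$. Hence, if $C$ is large enough in the definition of $H_w$, we have
$$
|\Gamma_\kappa(\xi)|_w\,\theta_w^{|\kappa|}\le|d_k|_w^{-1}\quad(w\text{ finite},\ |\kappa|\le k),\qquad
\sum_\kappa|\Gamma_\kappa(\xi)|_w\,\theta_w^{|\kappa|}\le2\quad(w\text{ infinite}).
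$$
In (\ref{leaf}), only the indices with $|\kappa|\le k$ contribute to the terms of degree at most $k$. So each component of $c(t)$ has $\|\cdot\|_k\le|c|_w|d_k|_w^{-1}$ for finite $w$, and $\|\cdot\|_\infty\le2n|c|_w$ for infinite $w$. We conclude by Notation~\ref{coord}\,(iii) and submultiplicativity.
\end{proof}

\begin{proposition}\label{vanish}
There are $C_1,C_2$ such that the following holds with
\begin{equation}\label{param}
\gamma=\lceil20C_1/\eps\rceil,\qquad L=\lceil C_2\,\eps^{-e-1}\log(2/\eps)\rceil,\qquad T=\lfloor N/\log L\rfloor .
\end{equation}
For all large $N$ and all $j\in J$, the series $\ev_j(P)$ has order at least $T$.
\end{proposition}

\begin{proof}
For the moment let $\gamma,L$ be arbitrary, with $L\ge\max(8/\eps,C_0\gamma^e)$, and let $T=\lfloor N/\log L\rfloor$. Let $j=(\xi,c)$, and suppose that $F=\ev_j(P)$ has order less than $T$. Let $F_\kappa t^\kappa$ be its least term for the graded lexicographic order, so that $F_\kappa\in E^\times$. Let $T_0=O(1)$ be the largest order of the series $g(z(t),\varphi(t))$, for $w\in\W(\xi,c)$, and put $T'=T+T_0$. Define
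$$
\Pi_w=\begin{cases}
t_w^{-T'}\max(1,|\xi|_w)^{eN}\,|\dd(T',L)|_w^{-1}&(w\text{ finite}),\\[2pt]
t_w^{-T'}\bigl(2\max(1,|\xi|_w)\bigr)^{eN}N^e\,|P|&(w\text{ infinite}).
\end{cases}
$$
By Lemma~\ref{radii}, we have at every place
\begin{equation}\label{trivial}
|F_\kappa|_w\le t_w^{-T'}\|F\|_{T'}\le O(1)\,\Pi_w ,
\end{equation}
where the factor $O(1)$ is $1$ for almost all $w$.

For $w\in\W(\xi,c)$ put $\tau_w=\log(R_w/|\xi|_w)>0$. Let $\W'$ be obtained from $\W(\xi,c)$ by removing the infinite places with $\tau_w<\eps/2$. By (\ref{cond}),
\begin{equation}\label{half}
\sum_{w\in\W'}n_w\tau_w\ge\tfrac12\,\eps\,(1+h(\xi)).
\end{equation}
Let $w\in\W'$ and $R'=R_w\exp(-\tau_w/4)$. Lemma~\ref{radii} gives $\|z_i(t)\|_\infty\le R'\exp(-\tau_w/2)$. For infinite $w$ this uses $\log(1+\eps/8)\le\tau_w/4$. The norm of $\mathcal S_a$, as a series in $z$ with the radius $R'$, is at most $O(1)\max(1,R_w)^{eN}$, multiplied by $N^e|P|$ if $w$ is infinite. By Proposition~\ref{pade}\,(i), the terms of degree less than $M$ contribute nothing to $\mathcal S_a(z(t))$. Hence $\|\mathcal S_a(z(t))\|_\infty$ is at most this norm times $\exp(-M\tau_w/2)$.

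By Lemma~\ref{elim},
$$
g(z(t),\varphi(t))\,F(t)=\sum_{a=1}^\delta\mathcal S_a(z(t))\,\psi_a(c(t)).
$$
The least term of the left side has degree at most $T'$. Its coefficient is $F_\kappa$ times a non-zero element of $E_w$ independent of $N$. Therefore
\begin{equation}\label{small}
|F_\kappa|_w\le O(1)\,\Pi_w\max(1,R_w)^{eN}\exp(-M\tau_w/2)\qquad(w\in\W').
\end{equation}

Apply the product formula to $F_\kappa$, using (\ref{small}) on $\W'$ and (\ref{trivial}) elsewhere. By (\ref{den}), (\ref{sumradii}) and $L\ge8/\eps$, we have
$$
\sum_wn_w\log\Pi_w\le C(1+h(\xi))(N+T\log L)+\log|P|+O(\log N).
$$
Also $\sum_wn_w\log^+R_w\le C$ and $T\log L\le N$. Using (\ref{half}) and Proposition~\ref{pade}\,(ii), and dividing by $1+h(\xi)$, we find
\begin{equation}\label{final}
\frac{\eps M}4\le C_1\Bigl(N+\frac{\gamma^e\log L}{L}\,M\Bigr)+O(\log N).
\end{equation}
Here $C_1$ does not depend on $\eps,\gamma,L$ or $J$. Now choose $\gamma$ and $L$ as in (\ref{param}). If $C_2$ is large enough, then $L\ge\max(8/\eps,C_0\gamma^e)$ and $C_1\gamma^e\log L\le\eps L/20$. The right side of (\ref{final}) is then at most $\eps M/10+O(\log N)$, which is a contradiction for large $N$.
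\end{proof}

Note that the parameters $\gamma$ and $L$ do not depend on $J$. We keep them from now on.

\section{A non-zero determinant and the end of the proof}

For a finite set $\Sigma\subset\Qb^e$, let $\omega(\Sigma)$ be the least degree of a non-zero polynomial vanishing on $\Sigma$. We have $\omega(\emptyset)=0$ and $\omega(\Sigma\cup\Sigma')\le\omega(\Sigma)+\omega(\Sigma')$. We use the following theorem, which is trivial for $e=1$.

\begin{theorem}[Waldschmidt \cite{Wa}, Skoda \cite{Sk}]\label{WS}
If a non-zero polynomial of degree $d$ in $e$ variables vanishes to order at least $k\ge1$ at each point of $\Sigma$, then $\omega(\Sigma)\le ed/k$.
\end{theorem}

For a finite set $J$ of leaves, write $\omega(J)=\omega(\{u(\xi):(\xi,c)\in J\})$.

\begin{proposition}\label{det}
There is $C_3$ such that every non-empty finite set $J$ of leaves has a non-empty subset $J'$ with
$$
\omega(J')\le C_3\bigl(\rho_L(J)-\rho_L(J\setminus J')\bigr)\log L .
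$$
\end{proposition}

\begin{proof}
Take $N$ large and $P$ as above. Let $J'=\{j\in J:\ev_j(P)\ne0\}$. This set is not empty, because $P\notin I_L(J)$. The derivations
$$
\nabla_i=\frac{\partial}{\partial u_i}-\sum_{l=1}^n(X\tilde A_i)_l\frac{\partial}{\partial X_l}\qquad(1\le i\le e)
$$
preserve $\kk[X]_L$ and $K[V^\circ][X]_L$, and they satisfy $\ev_j\circ\nabla_i=(\partial/\partial t_i)\circ\ev_j$. In particular they preserve $I_L(J)$ and $I_L(J\setminus J')$.

Let $\mathcal N$ be the smallest $\kk$-subspace of $\kk[X]_L$ which contains $I_L(J)$ and $P$ and is stable under the $\nabla_i$. Put $q=\dim\mathcal N$ and $\nu=q-\dim I_L(J)$. Since $\mathcal N\subset I_L(J\setminus J')$, we have
\begin{equation}\label{nu}
1\le\nu\le\rho_L(J)-\rho_L(J\setminus J').
\end{equation}
The span of $I_L(J)$ and of the derivatives of $P$ of order at most $k$ grows strictly with $k$ until it equals $\mathcal N$. So $\mathcal N$ has a basis $B_1,\ldots,B_q$ consisting of a basis of $I_L(J)$, chosen in $K[V][X]$ independently of $N$, and of $\nu$ derivatives of $P$ of order less than $\nu$. We multiply the latter by a fixed power of $b$, so that their coefficients become polynomials in $z$ of degree at most $eN+O(1)$. By Proposition~\ref{vanish}, every $\ev_j(B_l)$ has order at least $T-\nu$.

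Let $W$ be a minor of order $q$ of the coefficient matrix of the $B_l$ which is non-zero on $V$. It is a polynomial in $z$ of degree at most $d=\nu eN+O(1)$. We claim that
\begin{equation}\label{order}
W(z(t))\ \text{has order at least }T-\nu\ \text{at every leaf }j=(\xi,c)\in J'.
\end{equation}

Put $\mathcal O=E[[t]]$, and let $\mathcal F$ be its fraction field. Let $U\in{\rm GL}_n(\mathcal O)$ satisfy $\partial U/\partial t_i=\tilde A_iU$ and $U(0)=1$. The linear forms $X'=XU$ are killed by the $\nabla_i$, and $\ev_j(X')=c$. The monomials of degree $L$ in $X'$ form a basis of $\mathcal O[X]_L$. Let $B'_1,\ldots,B'_q$ be the reduced echelon basis of $\mathcal N\otimes_\kk\mathcal F$ with respect to these monomials. Each $\nabla_iB'_l$ lies in this space and has zero pivot coefficients, so it is zero. Thus $B'_l\in E[X']_L$.

Write $B=\Theta B'$ for the two bases, viewed as columns. The entries of $\Theta$ are the pivot coefficients of the $B_l$, so they lie in $\mathcal O$. It follows that $\det\Theta$ divides $W(z(t))$ in $\mathcal O$. The column $\ev_j(B')$ has entries in $E$, and it is non-zero because $\ev_j(P)\ne0$. Finally
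$$
\det\Theta\cdot\ev_j(B')={\rm adj}(\Theta)\,\ev_j(B),
$$
and the right side has order at least $T-\nu$. This proves (\ref{order}).

By Notation~\ref{coord}\,(ii), $W_1=b_1^dW$ lies in $K[u,\vartheta]$, and its norm to $K[u]$ is a non-zero polynomial $W_2$ of degree at most $Cd$. The characteristic equation of $W_1$ shows that $W_2$ is a multiple of $W_1$ in $K[u][W_1]\subset K[V]$. So $W_2$ vanishes to order at least $T-\nu$ at $u(\xi)$, for every $(\xi,c)\in J'$. For large $N$, Theorem~\ref{WS} gives
$$
\omega(J')\le\frac{eC(\nu eN+O(1))}{T-\nu}\le C_3\,\nu\log L .
$$
Together with (\ref{nu}), this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{quant}$]
By Proposition~\ref{det} and induction on the number of leaves, every finite set $J$ of leaves satisfies
$$
\omega(J)\le C_3\,\rho_L(J)\log L\le C_3(L+1)^{n-1}\log L .
$$
The polynomials in $u$ of degree at most the right side form a vector space of finite dimension. A non-zero one vanishes on each finite subset of $\Xi_\eps\cap V^\circ$, so a non-zero one vanishes on the whole set. Its product with $b$ vanishes on $\Xi_\eps\cap V$ and not on $V$. By (\ref{param}), its degree is as stated.
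\end{proof}

\section{Lerch functions and $p$-adic polylogarithms}

We first recall the function behind Coleman's polylogarithm. Put $\ell_s(z)=\sum_{p\nmid k}z^k/k^s$. Then $z\ell_s'=\ell_{s-1}$ and $\ell_0=z/(1-z)-z^p/(1-z^p)$. In the variable $y=z/(1-z)$ we have $\sum_k\binom kl z^k=(1+y)y^l$. Hence, for $j\ge0$,
$$
\ell_s(z^{p^j})=(1+y)\sum_{l\ge0}a_ly^l ,
$$
where the $a_l\in\Q$ are the Mahler coefficients of the function equal to $(k/p^j)^{-s}$ on $p^j\Z_p^\times$ and to $0$ elsewhere on $\Z_p$. We have $|a_l|\le2^l$, and ${\rm lcm}(1,\ldots,l)^sa_l\in\Z$. So this is a $G$-function of $y$. The function of $k$ is locally analytic, so by Amice's theorem \cite{Am} the series has $p$-adic radius of convergence \emph{greater than $1$}.

The substitution $z\mapsto z^p$ is a rigid analytic self-map of the disc $|y|_p\le1$. So on this disc the series for $\ell_s(z^{p^j})$ is obtained from the series for $\ell_s(z)$ by composition. If $\zeta\neq1$ is a root of unity of order prime to $p$, then $|\zeta/(1-\zeta)|_p=1$. By \cite[Proposition 6.2]{Co},
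\begin{equation}\label{coleman}
\Li_s(\zeta)-p^{-s}\Li_s(\zeta^p)=\ell_s(\zeta).
\end{equation}
Iterating (\ref{coleman}) around the orbit of $\zeta$ under $\zeta\mapsto\zeta^p$ expresses $\Li_s(\zeta)$ as a rational combination of the $\ell_s(\zeta^{p^j})$. In particular $\Li_s(\zeta)\in\Q_p(\zeta)$, and the Frobenius automorphism sends it to $\Li_s(\zeta^p)$.

\begin{lemma}\label{mono}
Let $\phi_1,\ldots,\phi_k\in\C(\tau)$ and $x_1,\ldots,x_k\in\Q$. Assume that each $\phi_i$ has a simple pole in $\C^\times$ at which $\phi_1,\ldots,\phi_{i-1}$ are regular. Let $y_{i,s}$ be holomorphic germs at a point of $\C^\times$ with
$$
y_{i,0}=\phi_i,\qquad\Bigl(\tau\frac d{d\tau}+x_i\Bigr)y_{i,s}=y_{i,s-1}\quad(1\le s\le r).
$$
Then the $y_{i,s}$ with $s\ge1$ are algebraically independent over $\C(\tau)$.
\end{lemma}

\begin{proof}
This is the classical monodromy argument, by induction on $k$. Let $\tau_0$ be the given pole of $\phi_k$. For $0\le l<r$, consider the loop which winds $l$ times around $0$, follows a fixed path to a point near $\tau_0$, encircles $\tau_0$, and returns by the same route. It fixes the $y_{i,s}$ with $i<k$, as well as $\log\tau$ and the powers of $\tau$. By successive integration, it adds to $(y_{k,s})_{1\le s\le r}$ a non-zero constant multiple of
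$$
\tau^{-x_k}\Bigl(\frac{(\log(\tau/\tau_0)-2\pi\sqrt{-1}\,l)^{s-1}}{(s-1)!}\Bigr)_{1\le s\le r}.
$$
For each $\tau$, these $r$ vectors are linearly independent, by Vandermonde's determinant. So the group they generate is Zariski dense in $\C^r$. A polynomial relation therefore holds identically in the variables $y_{k,s}$, and the induction hypothesis applies to its coefficients.
\end{proof}

The lemma also applies to formal solutions over any field of characteristic zero, at a point where the $\phi_i$ are regular. Indeed their coefficients lie in a finitely generated field, which we can embed into $\C$.

By Lemma~\ref{mono} and Facts~\ref{facts}, we have the following two $G$-systems over $\Q$, for any bound on the degree and any $q\ge1$.
\begin{itemize}
\item[(L)] The monomials of bounded degree in the $\Phi_s(x,z_i)$, $1\le s\le r$. We take $R_v=1$ for all $v$, and put $Z=\{1\}$.
\item[(P)] The monomials of bounded degree in the $\ell_s(z_i^{p^j})$, $1\le s\le r$, $0\le j<q$, in the variables $y_i=z_i/(1-z_i)$. We take $R_p>1$, and $R_v\le1$ elsewhere. Let $Z$ be the group of $p^q$-th roots of unity.
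\end{itemize}
In both cases we can choose $Q$ so that $Q\ne0$ means $z_i\notin Z\cup\{0,\infty\}$ for all $i$. We describe subvarieties in the coordinates $z_i$.

\begin{lemma}\label{nonspecial}
{\rm(i)} If $\alpha_1,\ldots,\alpha_m\in\Qb^\times$ are pairwise distinct, the line $\{(\alpha_1\tau,\ldots,\alpha_m\tau)\}$ is not special for {\rm(L)}.

{\rm(ii)} Let $G\subset\Gm^m$ be a subtorus on which the characters $z_1,\ldots,z_m$ are non-trivial and pairwise multiplicatively independent. Then the closure of a translate of $G$ is special neither for {\rm(L)} nor for {\rm(P)}.
\end{lemma}

\begin{proof}
If a variety is special, the germs of the $\Phi_s(x,z_i)$, or of the $\ell_s(z_i^{p^j})$, at some point $\xi$ satisfy a non-zero polynomial relation whose coefficients are regular functions on it. In case (i) this contradicts Lemma~\ref{mono}, applied with the poles $1/\alpha_i$.

In case (ii), let $a=(a_1,\ldots,a_m)$ run through the lattice of cocharacters of $G$, and restrict the relation to the curve $z_i=\xi_i\tau^{a_i}$. The restriction is non-zero if $a$ avoids a proper algebraic subset, namely the tangent cone at $\xi$ of a non-zero coefficient. The $a_i$ are non-zero, pairwise non-proportional linear forms on the lattice. Choose an open cone on which they do not vanish and their ratios are bounded. Outside finitely many hyperplanes, the lattice points of this cone have all ratios $a_{i'}/a_i$, $i'\ne i$, with denominator greater than $m|Z|$. Fix $a$ with all these properties.

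Let $\zeta\in Z$ and fix $i$. When $\tau$ runs through the solutions of $z_i(\tau)=\zeta$, each $z_{i'}(\tau)$ with $i'\ne i$ takes more than $m|Z|$ values, equally often. So there is a solution with $z_{i'}(\tau)\notin Z$ for all $i'\ne i$. For (L), take $\zeta=1$. For (P) and the function $\ell_0(z_i^{p^j})$, take $\zeta$ of exact order $p^{j+1}$, and order the functions by increasing $j$. After multiplying the germs by non-zero constants, we are in the situation of Lemma~\ref{mono}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{lerch}$]
Use (L) with degree $D$. Condition (\ref{metric}) gives $0<|\xi_i|_w<1$, so $Q(\xi)\ne0$. If the values are not $D$-independent, then $\xi\in\Xi_\eps$. By Lemma~\ref{nonspecial}, neither $\A^m$ nor the line is special. Apply Theorem~\ref{quant} to each of them. For $\A^m$, take the norm of the resulting polynomial and clear denominators.
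\end{proof}

\begin{proof}[Proof of Theorem~$\ref{roots}$]
We may assume that $K$ is Galois over $\Q$. The closed subgroup of $\prod_{l\in S}\Z_l^\times$ generated by $p$ is open, so $K(\mu_S)$ has a finite number $g_0$ of places above $p$. Any relation under consideration is defined over some field $E=K(\zeta)$, $\zeta\in\mu_S$, which contains the $\zeta_i$. As $E$ is Galois over $\Q$, the place $w$ induced by $E\subset\C_p$ satisfies $n_w\ge1/g_0$.

(i) Let $\Sigma$ be the set of tuples in $\mu_S^m$ for which the values are not $D$-independent. For such a tuple, $\xi=(\alpha_i\zeta_i)_i$ has $h(\xi)=h(\alpha)$ and $|\xi|_w=|\alpha|_p<1$. So $\xi\in\Xi_\eps$ for the system (L), with $\eps>0$ independent of the tuple.

By Laurent's theorem \cite{La}, the Zariski closure of $\Sigma$ in $\Gm^m$ is a finite union of translates of subtori by torsion points. Consider one of its irreducible components. If it is a point, its coordinates have bounded order. Otherwise its translate by $\alpha$ contains a dense subset of $\Xi_\eps$, and is special by Theorem~\ref{quant}. By Lemma~\ref{nonspecial}\,(ii), an identity $z_i^a=1$, or $z_i^a=z_j^b$ with $i\ne j$, then holds on the component, with non-zero exponents. There are finitely many components, so for large $B$ no element of $\Sigma$ is $B$-free.

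(ii) Put $q=rm$. Let $\Sigma$ be the set of tuples in $(\mu_S\setminus\{1\})^m$ for which the point $\mathbf x=(\Li_s(\zeta_i))_{s,i}$ lies on a hypersurface $Y\subset\A^q$ of degree at most $D$ defined over some $E$ as above. Let $\sigma\in{\rm Gal}(\Qb_p/\Q_p)$ lift the Frobenius automorphism; it preserves $E$. Let $\Lambda$ be the linear map multiplying the coordinate $(s,i)$ by $p^{-s}$. By (\ref{coleman}),
$$
\sigma^j\mathbf x-\Lambda\,\sigma^{j+1}\mathbf x=\bigl(\ell_s(\zeta_i^{p^j})\bigr)_{s,i}\qquad(0\le j<q).
$$
Hence the point $(\ell_s(\zeta_i^{p^j}))_{s,i,j}$ of $\A^{q^2}$ lies in the image of $Y\times\sigma Y\times\cdots\times\sigma^qY$ under a linear map defined over $\Q$. This product has dimension $(q+1)(q-1)<q^2$ and degree at most $D'=D^{q+1}$. So its image lies in a hypersurface of degree at most $D'$ defined over $E$.

We have thus found a linear relation for the system (P) with degree $D'$, at the point $y=(\zeta_i/(1-\zeta_i))_i$. Here $Q(y)\ne0$, $h(y)\le m\log2$ and $|y|_w=1<R_p$. So $y\in\Xi_\eps$, with $\eps>0$ independent of the tuple. We conclude as in (i).
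\end{proof}

\section{Examples}

\begin{example}
Let $p=5$ and $S=\{3\}$, and let $\zeta$ have order $3^{2k}$. The pair $(\zeta,\zeta^{1+3^k})$ is $B$-free when $3^k>2B$. So, for given $r$ and all large $k$, the $2r+1$ numbers
$$
1,\ \Li_1(\zeta),\ldots,\Li_r(\zeta),\ \Li_1(\zeta^{1+3^k}),\ldots,\Li_r(\zeta^{1+3^k})\in\Q_5(\zeta)
$$
are linearly independent over $\Q(\mu_S)$.
\end{example}

\begin{example}
Let $\alpha$ be any non-zero even integer, $p=2$ and $S=\{3,5\}$. For all but finitely many $\zeta\in\mu_S$, the $2$-adic numbers $1,\Phi_1(x,\alpha\zeta),\ldots,\Phi_r(x,\alpha\zeta)$ are linearly independent over $\Q(\mu_S)$. If $4\nmid\alpha$, the proximity here is at most $\log2$, while the height $\log|\alpha|$ is as large as we like.
\end{example}

\begin{example}
Let $d\ge2$ and $b\ge3$ be integers, and let $\beta>b$ be the real root of $X^d-bX^{d-1}-1$. The other roots lie in the open unit disc, so $\beta$ has degree $d$ and $h(\beta)=(\log\beta)/d$. There is $C=C(r,m)$ such that the real numbers $1$ and $\Li_s(1/(i\beta))$, for $1\le s\le r$ and $1\le i\le m$, are linearly independent over $\Q(\beta)$ whenever
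$$
\log b\ge C\,d^{\,1-1/(2rm+1)} .
$$
Indeed a relation puts the point $(1/(i\beta))_i$ in $\Xi_\eps$, with $\eps\gg\min(1,(\log b)/d)$, for the system (L) with $n=rm+1$. Its $d$ conjugates lie in $\Xi_\eps$ and on one non-special line, so $d\ll\eps^{-2rm-1}$ by Theorem~\ref{quant}. If $\log b<d$, this contradicts the displayed inequality for large $C$. If $\log b\ge d$, the point belongs to a fixed finite set, which is also excluded for large $C$. The criterion of \cite{DHK2} requires $\log b$ to grow at least linearly in $d$.
\end{example}

\begin{example}\label{exneed}
Let $a\ge b\ge1$ be coprime integers, $u=1+p^k$ and $\xi=(1-u^a,1-u^b)$. The relation $b\,\Li_1(\xi_1)=a\,\Li_1(\xi_2)$ holds in $\Q_p$, with proximity at least $k\log p$, and $h(\xi)\le a\log u$. If $a\le1/(2\eps)$, then $\xi\in\Xi_\eps$ for all large $k$. So the closure of $\Xi_\eps$ contains all the curves $(1-z_1)^b=(1-z_2)^a$ with $a\le1/(2\eps)$. Their total degree is $\gg\eps^{-3}$ for small $\eps$. The degree in Theorem~\ref{quant} must therefore grow at least like a power of $1/\eps$.
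\end{example}

\end{document}
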